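\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[CscK metrics and singular fibres]{Constant scalar curvature K\"ahler metrics on fibred surfaces with arbitrary singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex surface fibred over a curve, with general fibre $F$ of genus at least $2$. This article shows that, for large $r$, the class $K_X+rF$ contains a constant scalar curvature K\"ahler metric whenever it is a K\"ahler class. This removes the submersion hypothesis from a theorem of Fine. The first step is a numerical criterion, valid in every dimension and sharp apart from a case of equality, which involves the log canonical models of the singular fibres. The second uses the minimal model program to verify the criterion on surfaces.
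\end{abstract}

\maketitle

\section{Introduction}

This article concerns constant scalar curvature K\"ahler (cscK) metrics on fibred surfaces whose fibres are allowed to degenerate. Let $\pi\colon X\to\Sigma$ be a holomorphic map from a compact connected complex surface onto a smooth curve. Assume that the fibres are connected and that the general fibre has genus at least $2$. Write $K$ for the canonical class of $X$ and $F$ for the class of a fibre, and put
\[
\kappa_r=K+rF .
\]
As $\kappa_r^2>0$ for large $r$, the surface is projective. The class $\kappa_r$ is K\"ahler for large $r$ exactly when $K$ is positive on every curve in a fibre. Equivalently, no fibre contains a smooth rational curve of self-intersection $-1$ or $-2$.

Fine \cite{fine} found cscK metrics in these classes, parametrised differently, when $\pi$ is a submersion. That assumption can be dropped altogether.

\begin{theorem}\label{main}
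Let $\pi\colon X\to\Sigma$ be as above. If $\kappa_r$ is a K\"ahler class for all large $r$, then it contains a cscK metric for all large real $r$.
\end{theorem}

The base may have any genus, and the fibres may be reducible, non-reduced and arbitrarily singular. Section \ref{loose} shows that $r$ must in general be large. It also shows that, if $(-2)$-curves are allowed, the conclusion can fail for the K\"ahler classes next to $\kappa_r$.

\subsection{A numerical criterion}

Now let $X$ be a smooth projective variety of dimension $n\geq2$, and let $\pi\colon X\to\Sigma$ be a map onto a smooth curve with connected fibres. Assume that
\begin{equation}\label{standing}
K\text{ is $\pi$-nef}\qquad\text{and}\qquad d:=K^{n-1}\cdot F>0 .
\end{equation}
For $p\in\Sigma$, let $W\to X$ be a log resolution of the fibre $F_p$, and let $D$ be the reduced preimage of $F_p$. Let $(Y_p,D_{Y_p})$ be the log canonical model of $(W,D)$ over $\Sigma$, and define
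\[
\ell_p=(K_{Y_p}+D_{Y_p})^n-K^n .
\]
This number is positive, and it equals $nd$ if $F_p$ is smooth (Lemma \ref{model}).

\begin{theorem}\label{criterion}
Assume \eqref{standing} and fix an ample class $H$. Consider the ample classes $L=\kappa_r+\eps H$ with $0\leq\eps\leq r^{-2}$. For all large $r$ the following hold.
\begin{enumerate}
\item If $K^n+2\ell_p>0$ for every $p\in\Sigma$, then $L$ contains a cscK metric.
\item If $K^n+2\ell_p<0$ for some $p\in\Sigma$ and $L$ is rational, then $L$ contains no cscK metric.
\end{enumerate}
\end{theorem}

\subsection{Earlier work}

For submersions, Fine's construction was extended in \cite{fine2,ds}. When $K$ is nef, cscK metrics are obtained by combining the $J$-equation with the existence theorem of Chen and Cheng \cite{sw,cc,jss,sd-min}. The case of Theorem \ref{main} in which $\Sigma$ has positive genus is within reach of those methods, so the new content lies over $\PP^1$.

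For Calabi--Yau fibres, Hattori \cite{hattori} characterised uniform stability of the adiabatic classes by twisted log K-stability of the base. Theorem \ref{criterion} is a counterpart for fibres of general type, in which the point $p$ carries the weight $1-\ell_p/(nd)$. Hattori also computed, for any fibration over a curve, the adiabatic limit of the $\delta$-invariant in terms of the log canonical thresholds $\lct_p=\lct(X,F_p)$.

The closest earlier result is due to Sj\"ostr\"om Dyrefelt \cite{sd}. He finds cscK metrics in $\kappa_r$, for large rational $r$, on the blow-up of a general, sufficiently positive Lefschetz pencil in any dimension. His proof bounds the entropy and energy parts of the Mabuchi functional separately, using Hattori's limit for the first. For other fibrations these separate bounds lead to the condition $K^n+2nd\lct_p>0$, which is not sharp. For example, take a general pencil of plane curves of degree $m\geq5$ one of whose members is a union of $m$ concurrent lines. Then $K^2+4d\lct_p=(m-3)(5-m)\leq0$, yet Theorem \ref{main} applies.

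\subsection{Ruled surfaces}

One family of surfaces falls in the case of equality in Theorem \ref{criterion}. It can be treated directly.

\begin{lemma}\label{ruled}
Let $\pi\colon X\to\Sigma$ be as in Theorem \ref{main}, and suppose that $X$ is also a $\PP^1$-bundle over a curve $B$. Then every K\"ahler class on $X$ contains a cscK metric.
\end{lemma}

\begin{proof}
Let $f$ be a fibre of the bundle, $k=F\cdot f>0$, and $\gamma$ the genus of $B$. From $K\cdot f=-2$ and $K^2=8(1-\gamma)$ it follows that $K\equiv-(2/k)F+(2\gamma-2)f$. Hence $K\cdot F=k(2\gamma-2)$, and by Riemann--Hurwitz the smooth fibres of $\pi$ are \'etale over $B$.

Choose a Galois \'etale cover $B'\to B$ dominating three such fibres. The pulled back bundle has three disjoint sections, so it is $B'\times\PP^1$. Holomorphic maps $B'\to\mathrm{PGL}_2(\mathbb C)$ are constant, so the finite deck group acts diagonally and preserves a round metric on $\PP^1$. The invariant products of constant curvature metrics descend to $X$, and they fill its K\"ahler cone.
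\end{proof}

\subsection{Outline of proof}

No approximate solution is constructed. The proof verifies the divisorial stability of Boucksom and Jonsson, which Section \ref{general} expresses as the positivity of an integral along a path of big classes. Section \ref{pointwise} bounds the integrand from below. The bound depends on whether the base locus has swallowed a whole fibre, and it treats entropy and energy together. Section \ref{integral} integrates these bounds and proves Theorem \ref{criterion}. Section \ref{surfaces} shows that $K^2+2\ell_p>0$ for the surfaces of Theorem \ref{main}, apart from those of Lemma \ref{ruled}. The last two sections give examples and discuss higher dimensions.

\section{General properties of volumes and stability}\label{general}

Pull-backs of classes to birational models are left implicit, and $A(E)$ denotes the log discrepancy of a prime divisor $E$ over $X$. The letter $C$ in an estimate denotes a constant which may change from line to line.

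\subsection{Volumes}

The following facts are standard \cite{bfj,nakayama}. Let $M$ be a big class on a smooth projective $n$-fold, and let $P=\langle M^{n-1}\rangle$ be its positive product.
\begin{enumerate}
\item[(V1)] On the big cone, $\vol^{1/n}$ is concave and $\vol$ is $C^1$, with derivative $n\,\theta\cdot P$ in the direction $\theta$. Moreover $M\cdot P=\vol(M)$, $P$ is non-negative on effective divisors, and $P=M^{n-1}$ if $M$ is nef.
\item[(V2)] If $\theta$ is nef, then $\theta\cdot P\geq(\theta^n)^{1/n}\vol(M)^{1-1/n}$. Adding an effective divisor to $M$ does not decrease $\theta\cdot P$.
\item[(V3)] If there is an $\eta>0$ such that every effective $\R$-divisor numerically equivalent to $M$ contains $\eta E$, then $E\cdot P=0$.
\end{enumerate}

\subsection{Divisorial stability}

Let $L$ be an ample real class and put $V=L^n$.

\begin{definition}
A \emph{path} consists of a smooth birational model $\rho\colon W\to X$, a number $T>0$, and effective $\R$-divisors $\Delta_\lambda$ on $W$ for $0\leq\lambda<T$. They are supported on a fixed finite set of prime divisors. Each coefficient is the maximum of finitely many functions $\max(\lambda-t,0)/s$, with $t\geq0$ and $s\in\Q_{>0}$. The classes $M_\lambda=L-\Delta_\lambda$ are required to be big.
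\end{definition}

Along a path, define the following functions of $\lambda$:
\begin{gather*}
P=\langle M_\lambda^{n-1}\rangle,\qquad v=\vol(M_\lambda),\qquad u=v/V,\qquad j=L\cdot P-v=\Delta_\lambda\cdot P,\\
a=\sum_{E\subset\operatorname{supp}\Delta_\lambda}A(E)\,E\cdot P,\qquad m=a+K\cdot P-u\,K\cdot L^{n-1}.
\end{gather*}
These functions are unchanged on passing to a higher model and taking strict transforms. By (V1), $u^{1/n}$ is concave and non-increasing, with $u(0)=1$. By (V2),
\begin{equation}\label{jbound}
V\geq j\geq v\,(u^{-1/n}-1)\geq v(1-u)/n .
\end{equation}

The next theorem is a restatement of known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item If there is a $c>0$ such that $\int_0^Tm\geq c\int_0^Tj$ for every path, then $L$ contains a cscK metric.
\item If $L$ is rational and contains a cscK metric, then $\int_0^Tm\geq0$ for every path.
\end{enumerate}
\end{theorem}

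\begin{proof}
Let $\nu=\sum\nu_i\delta_{\xi_i}$ be a probability measure supported on finitely many valuations $\xi_i=s_i\ord_{E_i}$. Here $s_i\in\Q_{\geq0}$, and $s_i=0$ gives the trivial valuation. For $t_i\geq0$, let $\Delta_\lambda$ be the least effective divisor with $s_i\ord_{E_i}\Delta_\lambda\geq\lambda-t_i$ whenever $s_i>0$. Stop this path when $M_\lambda$ ceases to be big, or when $\lambda$ reaches the $t_i$ belonging to the trivial valuation. Put $S_L(t)=\int_0^Tu\,d\lambda$. This function is concave, and adding a constant to every $t_i$ adds that constant to $S_L$.

By \cite[\S2]{bj} (see also \cite[\S10]{mw}), the energy of $\nu$ is
\[
\|\nu\|_L=\max_t\Big(S_L(t)-\sum\nu_it_i\Big).
\]
It is $C^1$ and homogeneous of degree one in $L$. The $\beta$-invariant is
\[
\beta(\nu)=\sum\nu_is_iA(E_i)+\nabla_K\|\nu\|_L .
\]
If $\beta\geq c\|\cdot\|_L$ for some $c>0$, then $L$ contains a cscK metric. For rational $L$ this is the theorem of Li \cite{li} combined with \cite[Theorem D]{bj}. For general $L$ it is \cite[Theorem A]{mw} together with the valuative criterion proved there. Conversely, a cscK metric in a rational class implies $\beta\geq0$, by \cite[Theorem A]{bj-ytd}.

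At a maximising $t$ one has $\nu_i=\partial S_L/\partial t_i$ and $\nabla_\theta\|\nu\|_L=\nabla_\theta S_L(t)$. Differentiating under the integral sign, using (V1), gives
\[
\sum\nu_is_iA(E_i)=\frac nV\int_0^Ta,\qquad
\nabla_\theta\|\nu\|_L=\frac nV\int_0^T\big(\theta\cdot P-u\,\theta\cdot L^{n-1}\big).
\]
Taking $\theta=L$ and $\theta=K$ shows that $\|\nu\|_L=\frac nV\int j$ and $\beta(\nu)=\frac nV\int m$. Finally, by concavity of $S_L$, every path arises in this way from the measure with masses $\partial S_L/\partial t_i$.
\end{proof}

\subsection{The invariant $\ell_p$}

Assume \eqref{standing} from now on. By the basepoint-free theorem, $K$ is $\pi$-semiample.

\begin{lemma}\label{model}
There are a log resolution $W_p\to X$ of $F_p$, an isomorphism away from $F_p$, and effective $\Q$-divisors $G_p,Z_p$ on $W_p$ with the following properties.
\begin{enumerate}
\item $G_p+Z_p=\sum A(E)E$, summed over the components of the preimage of $F_p$.
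\item $K+G_p$ is the pull-back of $K_{Y_p}+D_{Y_p}$, and $Z_p$ is exceptional over $Y_p$.
\item $G_p\geq\lct_p\cdot F_p$, and $\ord_EG_p\leq A(E)$ for every prime divisor $E$ over $X$.
\end{enumerate}
Moreover $\ell_p=(K+G_p)^n-K^n\geq nd\lct_p>0$. If $F_p$ is smooth, then $G_p=F_p$ and $\ell_p=nd$.
\end{lemma}

\begin{proof}
For small $\eta>0$ the pair $(W,D-\eta F_p)$ is klt and of log general type over $\Sigma$. Hence $Y_p$ exists by \cite{bchm}, and it does not depend on $W$. Away from $p$, $X$ maps crepantly to $Y_p$. So $W_p$ can be chosen to dominate $Y_p$. Then $K_{W_p}+D=K+\sum A(E)E$ is the pull-back of $K_{Y_p}+D_{Y_p}$ plus an effective exceptional divisor $Z_p$ lying over $p$. This defines $G_p$ and gives (1) and (2).

The upper bound in (3) holds because $(W_p,D)$ is log canonical. The divisor $G_p-\lct_p\cdot F_p$ is at least $-Z_p$, and its negative is nef over $Y_p$. It is therefore effective, by the negativity lemma. Since $K$ and $K+G_p$ are $\pi$-nef,
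\[
\ell_p=G_p\cdot\sum_{i=0}^{n-1}(K+G_p)^i\cdot K^{n-1-i}\geq nd\lct_p .
\]
For a smooth fibre, take $W_p=X$.
\end{proof}

In particular $\ell_p$ takes finitely many values. Fix $s_0\geq0$ such that $K+s_0F$ and all the classes $K+G_p+s_0F$ are nef and big.

\section{Pointwise estimates}\label{pointwise}

Let $L=K+rF+\eps H$ be ample, with $r$ large and $0\leq\eps\leq r^{-2}$. Fix a path whose model dominates $W_p$ for every singular fibre. Constants are independent of $r$, $\eps$, $\lambda$ and the path. Put
\[
d_L=F\cdot L^{n-1},\qquad y=F\cdot P/d_L,\qquad k=(K+\eps H)^n-n\eps H\cdot L^{n-1}.
\]
Then $V=(K+\eps H)^n+nrd_L$, $d_L=d+O(\eps)$ and $k=K^n+O(r^{-1})$. By (V2), $y$ is non-increasing and lies in $[0,1]$.

\subsection{The energy}

\begin{lemma}\label{energy}
There is a constant $v_0$ with the following property. Let $G$ be either $0$ or one of the $G_p$, and put $\ell'=(L+G)^n-L^n$. If $v\geq v_0$, then
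\[
n\big((K+G)\cdot P-u\,K\cdot L^{n-1}\big)\geq\ell'+(1-u)k+\tfrac12(1-y)v .
\]
Here $\ell'=0$ if $G=0$, and $\ell'=\ell_p+O(\eps)$ if $G=G_p$. For every value of $v$,
\begin{equation}\label{crude}
K\cdot P-u\,K\cdot L^{n-1}\geq-s_0d_L-v .
\end{equation}
\end{lemma}

\begin{proof}
Since $F\cdot G=0$, the number $\ell'$ equals $(K+\eps H+G)^n-(K+\eps H)^n$, which gives its stated values. Define $s$ by $(L+G-sF)^n=v$, that is,
\[
nsd_L=V(1-u)+\ell' .
\]
Then $n(r-s)d_L=v-(K+\eps H)^n-\ell'=v+O(1)$. Choose $v_0$ so that $v\geq v_0$ implies both $r-s\geq s_0$ and $n(r-s)d_L\geq v/2$. The class $L+G-sF$ is then nef, so (V2) gives
\begin{equation}\label{kt}
(L+G)\cdot P\geq v+syd_L .
\end{equation}
Now substitute $K=L-rF-\eps H$ and use $H\cdot P\leq H\cdot L^{n-1}$. This gives
\begin{align*}
n\big((K+G)\cdot P-u\,K\cdot L^{n-1}\big)
&\geq nd_L(sy-ry+ru)-n\eps(1-u)H\cdot L^{n-1}\\
&=n(r-s)d_L(1-y)+\ell'+(1-u)k .
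\end{align*}
Inequality \eqref{crude} holds because $K+s_0F$ is nef and $K\cdot L^{n-1}\leq V$.
\end{proof}

\subsection{The entropy}

The effective $\R$-divisors numerically equivalent to $M_\lambda$ are the divisors $\rho^*\Gamma-\Delta_\lambda$, where $\Gamma\equiv L$ is an effective $\R$-divisor on $X$ with $\rho^*\Gamma\geq\Delta_\lambda$. Call such a $\Gamma$ \emph{admissible}.

\begin{definition}
The fibre $F_p$ is \emph{swallowed} at time $\lambda$ if there is an $\eta>0$ such that $\Gamma\geq\eta F_p$ for every admissible $\Gamma$.
\end{definition}

A swallowed fibre stays swallowed at all later times.

\begin{lemma}\label{swallowed}
If $F_p$ is swallowed, then $a\geq G_p\cdot P$.
\end{lemma}

\begin{proof}
Let $E$ be a component of $\rho^{-1}(F_p)$. If $E$ is not in the support of $\Delta_\lambda$, then $E\cdot P=0$ by (V3). For the remaining components, use $\ord_EG_p\leq A(E)$.
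\end{proof}

\begin{lemma}\label{unswallowed}
There is a constant $c>0$ such that $a\geq cj$ whenever no fibre is swallowed.
\end{lemma}

\begin{proof}
Let $E$ be a component of $\Delta_\lambda$. Choose $x\in\rho(E)$ and put $p=\pi(x)$. As $F_p$ is not swallowed, there is an admissible $\Gamma$ in which some component of $F_p$ has coefficient at most $1$. It suffices to bound $\mult_x\Gamma$ by a constant $c^{-1}$. Indeed, the standard inequality $\ord_E\Gamma\leq A(E)\mult_x\Gamma$ then gives $A(E)\geq c\ord_E\Delta_\lambda$, and so $a\geq c\,\Delta_\lambda\cdot P$.

Write $\Gamma=\Gamma'+\sum\gamma_iC_i$, where the $C_i$ are the components of $F_p$ and $\Gamma'$ contains none of them. Fix a very ample divisor $\Theta$ on $X$. Since $\Gamma'\cdot C_i\cdot\Theta^{n-2}\geq0$,
\[
\sum_{l\neq i}\gamma_l\,C_l\cdot C_i\cdot\Theta^{n-2}\leq(K+\eps H)\cdot C_i\cdot\Theta^{n-2}+\gamma_i\,|C_i^2\cdot\Theta^{n-2}| .
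\]
Thus a bound on $\gamma_i$ gives a bound on $\gamma_l$ for every $C_l$ meeting $C_i$. The fibre is connected, so all the $\gamma_i$ are bounded.

Next take $C_i\ni x$ and cut it by $n-2$ general members of $|\Theta|$ through $x$. This gives
\[
\mult_x\Gamma'\leq\Gamma'\cdot C_i\cdot\Theta^{n-2}\leq\Gamma'\cdot F\cdot\Theta^{n-2}=(K+\eps H)\cdot F\cdot\Theta^{n-2}.
\]
None of these bounds involves $r$. They are uniform in $p$ because only finitely many fibres are singular.
\end{proof}

\section{Integrating the estimates}\label{integral}

\subsection{Approximate concavity}

A priori only $u^{1/n}$ is concave. When $y$ is close to $1$, the function $u$ itself is nearly concave.

\begin{lemma}\label{concave}
Let $N\geq2$, and suppose that $y\geq1-N^{-2}$ on $(\lambda_1,\lambda_2)$. Then
\[
\int_{\lambda_1}^{\lambda_2}u\geq(\lambda_2-\lambda_1)\Big(\frac{u(\lambda_1)}2-\frac2N\Big).
\]
\end{lemma}

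\begin{proof}
Put $R=NV/(nd_L)$ and $\varphi=\vol(M_\lambda+RF)/V-N$. By (V1) and (V2), the derivative of $x\mapsto\vol(M_\lambda+xF)$ lies between $nyd_L$ and $nd_L$ for $x\geq0$. Hence $u-1/N\leq\varphi\leq u$.

The function $h=N\log(1+\varphi/N)$ is concave in $\lambda$, by (V1). Since $|\varphi|\leq1$, it satisfies $\varphi-1/N\leq h\leq\varphi$, and so $u-2/N\leq h\leq u$. The mean value of $h$ is at least the average of its two end values, and $u\geq0$ at the right-hand end.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{criterion}(1)]
Put $b=\max(0,-K^n)$, and choose $\delta>0$ with $\ell_p\geq b/2+2\delta$ for all $p$. Fix $N\geq2$ with $2b/N\leq\delta/4$. Increase $v_0$ so that $cv_0\geq2(b+1)$ and $v_0\geq bN^2$.

Given a path, let $\Omega$ be the set of times at which $v<v_0$. Let $\lambda_1$ be the infimum of the times at which some fibre is swallowed, with $\lambda_1=T$ if there are none. Put
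\[
J=\frac1V\int_0^{\lambda_1}j,\qquad T'=T-\lambda_1 .
\]

For $\lambda<\lambda_1$ outside $\Omega$, Lemma \ref{energy} with $G=0$ and Lemma \ref{unswallowed} give $nm\geq ncj-(b+1)(1-u)$. By \eqref{jbound}, the right-hand side is at least $ncj/2$. Using \eqref{crude} on $\Omega$,
\begin{equation}\label{early}
nm\geq\tfrac12ncj-C\mathbf 1_\Omega\qquad(\lambda<\lambda_1).
\end{equation}
Likewise, Lemma \ref{energy} with $G=G_p$, Lemma \ref{swallowed} and \eqref{crude} give
\begin{equation}\label{late}
nm\geq\delta+b\big(u-\tfrac12\big)+\tfrac12(1-y)v-C\mathbf 1_\Omega\qquad(\lambda>\lambda_1).
\end{equation}

Split $(\lambda_1,T)$ into an initial interval on which $y\geq1-N^{-2}$ and a final one on which $y<1-N^{-2}$. Either may be empty. On the final interval $nm\geq\delta-C\mathbf 1_\Omega$, because $v_0\geq bN^2$. On the initial interval apply Lemma \ref{concave}. Writing $\tau=1-u(\lambda_1)$, or $\tau=0$ if $T'=0$, the result is
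\begin{equation}\label{sum}
n\int_0^Tm\geq\tfrac12ncVJ+\big(\tfrac34\delta-\tfrac12b\tau\big)T'-C|\Omega| .
\end{equation}

It remains to control the two negative terms. Let $\omega=u^{1/n}$. Fix $\eta\in(0,1/3]$ with $b(1-(1-2\eta)^n)\leq\delta/2$, and let $I$ be the interval on which $1-2\eta\leq\omega\leq1-\eta$. By \eqref{jbound}, $j/V$ is bounded below on $I$ by a positive constant, so
\[
|I\cap[0,\lambda_1]|\leq CJ .
\]
Suppose that $\omega(\lambda')\leq1-2\eta$. By concavity, $\omega$ decreases at a rate of at least $\eta/|I|$ after time $\lambda'$. As $\omega>0$, it follows that
\begin{equation}\label{time}
T-\lambda'\leq\omega(\lambda')\,|I|/\eta .
\end{equation}

If $b\tau>\delta/2$, then \eqref{time} applies with $\lambda'=\lambda_1$ and $I\subset[0,\lambda_1]$, so $T'\leq CJ$. In every case, then,
\[
\tfrac12b\tau T'\leq\tfrac14\delta T'+CJ .
\]
If $\Omega$ is non-empty, apply \eqref{time} with $\lambda'=\inf\Omega$, where $\omega=(v_0/V)^{1/n}$. This gives $|\Omega|\leq Cr^{-1/n}(J+T')$.

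Substitute these bounds into \eqref{sum}. Since $V\to\infty$ with $r$, and $j\leq V$, for all large $r$ one has
\[
n\int_0^Tm\geq\frac\delta4(J+T')\geq\frac{\delta}{4V}\int_0^Tj .
\]
Theorem \ref{known}(1) completes the proof.
\end{proof}

\subsection{Non-existence}

\begin{proof}[Proof of Theorem \ref{criterion}(2)]
Work on $W_p$. Let $\Delta_\lambda$ be the positive part of $\lambda F_p-G_p$, taken coefficient by coefficient, for $0\leq\lambda<T=r-s_0$. Fix $\lambda_*$, independent of $r$, with $\lambda_*F_p\geq G_p$.

For $\lambda>\lambda_*$ the class $M_\lambda=L+G_p-\lambda F$ is nef and big. Thus $y=1$, and \eqref{kt} is an equality with $s=\lambda$. The only other inequality in the proof of Lemma \ref{energy} loses $O(\eps r)=O(r^{-1})$. By Lemma \ref{model}, $a=G_p\cdot P+Z_p\cdot P$ and $Z_p\cdot P=O(\eps)$. Since $1-u=\lambda/r+O(r^{-1})$, this gives
\[
nm=\ell_p+(\lambda/r)K^n+O(r^{-1})\qquad(\lambda_*<\lambda<T).
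\]

For $\lambda\leq\lambda_*$, monotonicity gives $y=1$ and $v=V+O(1)$. Hence $a\leq CF\cdot P\leq C$. Also $K\cdot P\leq V-rd_L$, while $u\,K\cdot L^{n-1}=V-rd_L+O(1)$. So $m\leq C$ on this interval. Altogether,
\[
n\int_0^Tm\leq r\big(\ell_p+\tfrac12K^n\big)+C ,
\]
which is negative for large $r$. Now apply Theorem \ref{known}(2).
\end{proof}

\section{The inequality for surfaces}\label{surfaces}

\begin{proposition}\label{inequality}
Let $\pi\colon X\to\Sigma$ be a fibred surface such that $K\cdot C>0$ for every curve $C$ contained in a fibre. Then $K^2+2\ell_p>0$ for all $p$, unless $X$ is a $\PP^1$-bundle over a curve.
\end{proposition}

The proof uses ideas from the theory of open surfaces, in particular the peeling of twigs; see \cite{miyanishi}. Closely related formulae for the local invariants of a singular fibre appear in \cite{lt}.

Fix $p$, and let $D_X$ be the reduced fibre over $p$. Let $\rho\colon W\to X$ be the minimal sequence of blow-ups for which the reduced preimage $D$ of $D_X$ has simple normal crossings. The hypothesis has the following consequence:
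\begin{equation}\label{star}
\text{every curve $C\subset W$ disjoint from $D$ satisfies $K_W\cdot C>0$.}
\end{equation}
Indeed, such a curve lies in another fibre.

\subsection{Weights}

For a component $C$ of $D$, write $e(C)=-C^2$. A \emph{tip} is a rational component with $C\cdot(D-C)=1$. A \emph{hub} is a $\rho$-exceptional $(-1)$-curve with $C\cdot(D-C)\geq3$.

Define a weight $w(C)$ as follows. If $C$ is not $\rho$-exceptional, start with $K\cdot\rho(C)$. If $C$ arises by blowing up a point at which the reduced total transform of $D_X$ has multiplicity $\mu$, start with $\mu-2$. In either case, add $2/e(C)$ if $C$ is a tip. Finally, put
\[
I(W,D)=(K_W+D)\cdot(K_W+2D).
\]

\begin{lemma}\label{start}
$K^2+2\ell_p\geq I(W,D)+\sum_Cw(C)$.
\end{lemma}

\begin{proof}
The tips are pairwise disjoint. Otherwise $D$ would consist of two rational curves crossing once, and $F^2=0$ would force $K\cdot F<0$. Put $R=K_W+D-\sum C/e(C)$, summed over the tips. On a tip $(K_W+D)\cdot C=-1$, so $R^2=(K_W+D)^2+\sum1/e(C)$.

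On a common model, $R=(K+G_p)+Z-Z'$. Here $Z$ and $Z'$ are effective and supported over $p$, and $Z$ is exceptional over $Y_p$. The class $K+G_p$ is $\pi$-nef and orthogonal to $Z$, and $(Z-Z')^2\leq0$ by Zariski's lemma. Hence $R^2\leq(K+G_p)^2=K^2+\ell_p$.

Let $q$ be the number of blow-ups in $\rho$, so that $K^2=K_W^2+q$. Then
\[
K^2+2\ell_p\geq2R^2-K^2=I(W,D)+K_W\cdot D-q+\sum_{\text{tips}}\frac2{e(C)} .
\]
A blow-up at a point of multiplicity $\mu$ increases the canonical degree of the reduced total transform by $\mu-1$. So $K_W\cdot D-q=K\cdot D_X+\sum(\mu-2)$.
\end{proof}

\begin{lemma}\label{weights}
Every component of $D$ has $w\geq1$, with two exceptions.
\begin{enumerate}
\item[(a)] The curve obtained by blowing up a node of an irreducible component of $D_X$ has $w=0$. Together with that component it forms a cycle in the dual graph of $D$.
\item[(b)] The first exceptional curve over an ordinary cusp of $D_X$ has $w=2/3$.
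\end{enumerate}
Every $\rho$-exceptional $(-1)$-curve is a hub or of type \textup{(a)}. There is a hub over each ordinary cusp.
\end{lemma}

\begin{proof}
Only the exceptional curves with $\mu=2$ need to be checked. The centre is then a singularity $z_2^2=z_1^{l+1}$ of the total transform.

If $l=1$, minimality of $\rho$ forces case (a). If $l\geq3$, exactly one later centre lies on the new curve, which ends up as a tip with $e=2$ and so $w=1$. If $l=2$, exactly two later centres lie on it, and it ends up as a tip with $e=3$. In this last case the singularity has no smooth branch, so it is a point of $X$ and not an infinitely near point. This is case (b).

An exceptional $(-1)$-curve contains no later centre, so it meets the rest of $D$ in $\mu$ distinct points. This proves the last two statements.
\end{proof}

\subsection{Contracting curves}

\begin{lemma}\label{contract}
Let $\sigma\colon W\to W'$ be a birational morphism to a smooth surface, such that $D'=\sigma_*D$ has simple normal crossings. Suppose that $\sigma$ is an isomorphism over each node of $D'$ which lies on a cycle of the dual graph. Then:
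\begin{enumerate}
\item $\sigma$ is an isomorphism away from $D'$, and $p_a(D')=p_a(D)$;
\item $I(W,D)\geq I(W',D')-\#\{\text{components of $D$ contracted by $\sigma$}\}$;
\item no hub and no curve of type \textup{(a)} is contracted.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F^2=0$, not all of $D$ is contracted. Factor $\sigma$ into blow-ups $W_{i+1}\to W_i$, and let $D_i$ be the image of $D$ in $W_i$. It is a connected divisor contained in the total transform of $D'$, which has simple normal crossings. Let $\mu\leq2$ be the multiplicity of $D_i$ at the centre, and let $\iota\in\{0,1\}$ be the coefficient of the new curve in $D_{i+1}$.

If $\mu=0$, the preimage of the centre in $W$ contains a $(-1)$-curve disjoint from $D$. This contradicts \eqref{star}. By hypothesis, any node which is blown up disconnects the total transform of $D'$. So $(\mu,\iota)=(2,0)$ would make $D_{i+1}$ disconnected, and no contracted curve lies on a cycle.

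The remaining cases are $(\mu,\iota)=(1,0)$, $(1,1)$ and $(2,1)$. Each preserves $p_a$. The blow-up lowers $I$ by $(1+\iota-\mu)(1+2\iota-2\mu)$, which equals $0$, $1$ and $0$ respectively. Finally, a contracted $(-1)$-curve meets the rest of the total transform in at most two points, so it is not a hub.
\end{proof}

Run the minimal model program for $K_W+D$ (see \cite{km}). It gives a birational morphism $\psi\colon W\to Y$ to a $\Q$-factorial surface, with $(Y,D_Y)$ dlt, where $D_Y=\psi_*D\neq0$. One of the following holds:
\begin{enumerate}
\item[(i)] $K_Y+D_Y$ is nef;
\item[(ii)] $Y$ has Picard number one and $-(K_Y+D_Y)$ is ample;
\item[(iii)] $Y$ fibres over a curve, and $K_Y+D_Y$ is negative on the fibres.
\end{enumerate}

\subsection{Cases (i) and (ii)}

Each $\psi$-exceptional curve has discrepancy, with respect to $(Y,D_Y)$, strictly greater than minus its coefficient in $D$ \cite[Lemma 3.38]{km}. Let $x\in Y$ be a point over which $\psi$ is not an isomorphism. Then $x\in D_Y$. Otherwise the curves over $x$ would miss the connected divisor $D$, and the first of them to be contracted would contradict \eqref{star}. Moreover $x$ is not a node of $D_Y$, since blowing up a node gives discrepancy $-1$.

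Hence $(Y,D_Y)$ is plt at $x$. By \cite[Theorem 4.15]{km} there are two possibilities. Either $Y$ and $D_Y$ are smooth at $x$, or the minimal resolution of $x$ is a chain $C_1,\dots,C_l$ of rational curves, which the strict transform of $D_Y$ meets once, transversally, in $C_l$.

Let $W'$ be the minimal resolution of $Y$. The curves in these chains have non-positive discrepancy, so they belong to $D'$. Lemma \ref{contract} applies to $W\to W'$. Write $K_{W'}+D'$ as the pull-back of $K_Y+D_Y$ plus a divisor $Q$, which on each chain has the form $\sum b_iC_i$ with $0<b_i\leq1$.

The class $K_{W'}+D'$ has degree $-1$ on $C_1$ and degree $0$ on the other $C_i$. So each chain contributes $-b_1$ to $Q\cdot(K_{W'}+D')$, and $b_l-1$ to $Q\cdot D'$. The sum $b_l-b_1-1$ is at least $-l$. Together with Lemmas \ref{start} and \ref{contract}, this gives
\begin{equation}\label{caseone}
K^2+2\ell_p\geq(K_Y+D_Y)\cdot(K_Y+2D_Y)+S,
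\end{equation}
where
\[
S=\sum_Cw(C)-\#\{\text{components of $D$ contracted by $\psi$}\}.
\]

Hubs and curves of type (a) survive in $W'$. They also survive in $Y$, because a $(-1)$-curve of $W$ cannot map onto a curve of a chain. By Lemma \ref{weights}, the only negative contributions to $S$ are one term $-1/3$ for each ordinary cusp, and each cusp has its own hub. Some component not of type (a) survives, since curves on cycles are not contracted. Therefore
\begin{equation}\label{S}
S\geq\tfrac23\max(1,\#\text{hubs}).
\end{equation}

The product in \eqref{caseone} is non-negative in case (i). It is also non-negative in case (ii), unless $K_Y+2D_Y$ is ample. The proposition follows in these situations, and it remains to treat case (ii) with $K_Y+2D_Y$ ample.

In that case $Y$ is a log del Pezzo surface, so $\chi(\mathcal O_{W'})=1$. The pull-back of $D_Y$ has coefficients $c_i\in(0,1)$ on the chains. So the pull-back of $K_Y+2D_Y$ has round-up $K_{W'}+2D'-U$, where $U$ is the sum of those $C_i$ with $c_i\leq b_i$. Kawamata--Viehweg vanishing and Riemann--Roch give
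\[
0\leq\chi(2K_{W'}+2D'-U)=1+I(W',D')-2U\cdot(K_{W'}+D')-\chi(\mathcal O_U).
\]
Here $-U\cdot(K_{W'}+D')$ is the number of chains whose first curve lies in $U$. This is at most $\chi(\mathcal O_U)$, the number of connected components of $U$. Hence $I(W',D')\geq-1-\#\text{chains}$, and so
\[
K^2+2\ell_p\geq S-1 .
\]

It is now enough to show that $S>1$. Since $(K_{W'}+D')\cdot D'=(K_Y+D_Y)\cdot D_Y+Q\cdot D'<0$, one has $p_a(D)=0$. So $D$ is a tree of rational curves, and type (a) does not occur. By \eqref{S} it may be assumed that there is at most one hub. Then $\rho$ blows up at most one point of $X$. For every non-exceptional component $C$,
\[
S\geq w(C)-\tfrac13\ \text{ if that point is an ordinary cusp},\qquad S\geq w(C)\ \text{ otherwise}.
\]

If $D_X$ is irreducible, then $K\cdot D_X$ is positive and even, so $w(C)\geq2$. If $D_X$ is reducible, let $C$ be a component of $D$ as far as possible from the exceptional curves in the dual graph, or any tip if $W=X$. It is a non-exceptional tip, so $w(C)>1$. In the case of a cusp, $\rho(C)$ does not pass through the cusp. It is then a smooth rational curve with $e\geq3$, and $w(C)=e-2+2/e\geq5/3$. In every case $S>1$.

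\subsection{Case (iii)}

Here $W$ has a ruling whose general fibre $f$ satisfies $(K_W+D)\cdot f<0$. By \eqref{star}, $D\cdot f=1$. Thus $D=C_0+D_1+\dots+D_\nu$, where $C_0$ is a section and the $D_i$ are trees lying in distinct fibres of the ruling, each attached to $C_0$. Let $\gamma$ be the genus of $C_0$ and put $e_0=e(C_0)$.

Contract $(-1)$-curves in the fibres, never those meeting $C_0$, until a $\PP^1$-bundle $W'$ is reached. Then $D'$ consists of $C_0$ and $\nu$ fibres, and $K_{W'}\equiv-2C_0+(2\gamma-2-e_0)f$. Hence $I(W',D')=2-2\gamma+e_0-2\nu$. All but one component of each $D_i$ is contracted, so Lemmas \ref{start} and \ref{contract} give
\begin{equation}\label{casethree}
K^2+2\ell_p\geq\big(2-2\gamma+e_0-\nu+w(C_0)\big)+\sum_{i=1}^\nu\sum_{C\subset D_i}(w(C)-1).
\end{equation}

No $D_i$ contains a hub. For the contracted components this is Lemma \ref{contract}. If the component meeting $C_0$ is a $(-1)$-curve, then exactly one centre lies on it, so it has at most two neighbours. Type (a) does not occur either, as the dual graph of $D$ is a tree.

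Suppose first that $W\neq X$. Then $C_0$ is the only hub, so $\gamma=0$, $e_0=1$ and $w(C_0)=\nu-2$. The bracket in \eqref{casethree} equals $1$. There is at most one ordinary cusp, so the double sum is at least $-1/3$. Hence $K^2+2\ell_p>0$.

Suppose next that $W=X$. Then $w(C_0)\geq K\cdot C_0=2\gamma-2+e_0$, so the bracket is at least $2e_0-\nu$. Let $B_i$ be the component of $D_i$ meeting $C_0$, and let $x_i$ be the ratio of the multiplicities of $B_i$ and $C_0$ in $F_p$. The equation $F\cdot C_0=0$ gives $e_0=\sum x_i$, and $F\cdot B_i=0$ gives $x_i\geq1/e(B_i)$. Therefore
\[
K^2+2\ell_p\geq\sum_{i=1}^\nu\Big(\frac2{e(B_i)}-1+\sum_{C\subset D_i}(w(C)-1)\Big).
\]
Each component of $D_i$ is a smooth rational curve with $e\geq3$ and $w-1\geq e-3$. If one of them has $e\geq4$, the $i$-th term is positive. Otherwise they all have $e=3$. Since $D_i$ contains a tip, the $i$-th term is then at least $\frac23-1+\frac23>0$.

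So $K^2+2\ell_p>0$ unless $\nu=0$. If $\nu=0$, then $W=W'$ by Lemma \ref{contract}(1), and $X$ is a $\PP^1$-bundle. This proves Proposition \ref{inequality}.\qed

\section{Conclusion of the proof and examples}\label{loose}

\begin{proof}[Proof of Theorem \ref{main}]
As $\kappa_r$ is K\"ahler, $K$ is positive on every curve in a fibre. If $X$ is a $\PP^1$-bundle, apply Lemma \ref{ruled}. Otherwise Proposition \ref{inequality} shows that Theorem \ref{criterion}(1) applies, with $\eps=0$.
\end{proof}

\begin{example}[Small $r$]
Let $X_1$ be the blow-up of $\PP^2$ at one point, with exceptional curve $E$. Choose a very ample divisor $\Theta$ with $L_1=K_{X_1}+\Theta$ ample. Let $X$ be the blow-up of the base points of a general pencil in $|\Theta|$. Then $\kappa_r=L_1+(r-1)F$ is K\"ahler for every $r>1$.

The curve $E$ slope destabilises $(X_1,L_1)$, for some parameter $c$ with $L_1-cE$ ample \cite{rt}. The class $\kappa_r-cE$ is ample on $X$, and the slopes depend continuously on $r$. So $\kappa_r$ is slope unstable, and contains no cscK metric, for rational $r$ slightly larger than $1$.
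\end{example}

\begin{example}[Fibres containing $(-2)$-curves]
Let $f(x,y,z)$ be a general form of degree $m\geq4$. The surface $\{sf+tz^m=0\}\subset\PP^2\times\PP^1$ has $m$ singularities of type $A_{m-1}$, all in the fibre over $p=\{s=0\}$. Its minimal resolution $X$ satisfies \eqref{standing}, with $K^2=9-m^2$ and $d=m(m-3)$.

On the singular surface, the fibre over $p$ is $m$ times a line, and the pair formed with this line is plt. So $G_p=F_p/m$ and $\ell_p=2(m-3)$. Hence
\[
K^2+2\ell_p=-(m-1)(m-3)<0 .
\]
By Theorem \ref{criterion}(2), for large $r$ no rational class $\kappa_r+\eps H$ with $0<\eps\leq r^{-2}$ contains a cscK metric.
\end{example}

\section{Higher dimensions}

Theorem \ref{criterion} holds in every dimension. Its hypothesis is automatic when the fibres are not too singular.

\begin{corollary}
Let $X$ be a smooth projective $n$-fold fibred over a curve $\Sigma$, with $K$ relatively ample. Suppose either that $\Sigma\not\cong\PP^1$, or that $\lct_p>1/2$ for all $p$. Then $\kappa_r$ contains a cscK metric for all large $r$.
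\end{corollary}

\begin{proof}
If $\Sigma\not\cong\PP^1$, every rational curve lies in a fibre. So $K$ is nef by the cone theorem, $K^n\geq0$, and Theorem \ref{criterion} applies. If $\Sigma\cong\PP^1$ and $K+F$ is nef, then $K^n\geq-nd$. Lemma \ref{model} gives $2\ell_p>nd$, and the theorem applies again.

Otherwise there is an extremal ray on which $K+F$ is negative. Every curve $C$ in it has $-K\cdot C>F\cdot C\geq1$. So the ray has length at least $2$, and the fibres of its contraction are finite over $\Sigma$. By \cite{ando,wis}, the contraction is a $\PP^1$-bundle over a smooth variety $B$. Its fibres have $F\cdot C=1$, so $X\cong B\times\PP^1$ with $K_B$ ample. Products of K\"ahler--Einstein metrics then give the result.
\end{proof}

Three questions are left open. No explicit lower bound for $r$ is given. Theorem \ref{criterion} does not decide the case $K^n+2\min_p\ell_p=0$. Finally, the proof of Proposition \ref{inequality} is particular to surfaces, and it is not decided here whether $K^n+2\ell_p$ can be negative when $n\geq3$ and $K$ is relatively ample.

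\end{document}
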